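\documentclass[12pt]{article}
\usepackage{amssymb, latexsym, amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{rem}{Remark}
\newenvironment{proof}{\noindent {\em Proof. }}{\hfill $\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\fF}{\mathfrak F}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\no}{\noindent}
\title{Great Circle Fibrations in Higher Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Gluck and Warner proved in 1983 that the space of great circle
fibrations of $S^3$ deformation retracts to the Hopf fibrations. We
show that their theorem fails in higher dimension. For all large $j$,
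the sphere $S^{144j+39}$ has a smooth great circle fibration which
cannot be deformed to a Hopf fibration. Moreover, there is no
deformation retraction in any sufficiently large dimension congruent
to $3$ modulo $4$.
\end{abstract}

\section{Introduction}
A fibration of the round sphere $S^{2n+1}$ by oriented great circles
is determined by its base, which is a submanifold of the Grassmannian
of oriented $2$-planes. The basic examples are the Hopf fibrations,
cut out by the complex lines of an orthogonal complex structure.
General ones arise from the Blaschke conjecture. Their classification
up to homeomorphism and diffeomorphism was studied by Gluck, Warner
and Yang \cite{GWY}, Yang \cite{Y} and McKay \cite{Mc}.

For $n=1$ much more is known. The Grassmannian is then
$S^2\times S^2$, and Gluck and Warner \cite{GW} showed that the bases
are the graphs of strictly distance decreasing maps between the
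factors. Constant maps give the Hopf fibrations, and the space of all
great circle fibrations deformation retracts to these. Such a graph is
also carried to the graph of a constant map by mean curvature flow, by
the work of M.-P. Tsui and M.-T. Wang \cite{TW}, which K.-W. Lee and
Y.-I. Lee \cite{LL} extended to variable curvature.

Whether the Gluck--Warner theorem holds for $n>1$ has remained open,
to our knowledge even at the level of path components. The closest
result is due to Cahn, Gluck and Nuchi \cite{CGN1,CGN2}. They proved
an infinitesimal version of the retraction in every dimension, and
showed that every germ of a great circle fibration extends to the
whole sphere.

Let $\fF_n$ be the space of smooth oriented great circle fibrations of
$S^{2n+1}$, with the $C^\infty$ topology. Our two theorems answer the
question in the negative.

\medskip
\no {\bf Theorem \ref{thm1} } {\it For every sufficiently large $j$,
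the sphere $S^{144j+39}$ has a smooth great circle fibration which is
not carried to a Hopf fibration by any diffeomorphism isotopic to the
identity. Hence it cannot be deformed to a Hopf fibration, even
through smooth fibrations by arbitrary circles.}

\medskip
\no {\bf Theorem \ref{thm2} } {\it Let $n$ be odd and sufficiently
large, and choose $p\in\{2,6\}$ so that $8$ divides $2n+p$. Then
$\pi_p(\fF_n)$, based at a Hopf fibration, has a nonzero element of
finite order. Hence $\fF_n$ does not deformation retract to the Hopf
fibrations.}

\medskip
Theorem \ref{thm1} and its proof have the following consequences.

\medskip
\no {\bf Corollary \ref{cor1} } {\it In the dimensions of Theorem
\ref{thm1}, there is a base in $\fF_n$ whose mean curvature flow in
the Grassmannian cannot both stay in $\fF_n$ for all time and converge
smoothly to the base of a Hopf fibration.}

\medskip
\no {\bf Corollary \ref{cor2} } {\it The fibration in Theorem
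\ref{thm1} can be chosen arbitrarily $C^0$-close to a Hopf fibration,
and equal to it outside an arbitrarily small neighborhood of one
fiber.}

\medskip
Our lower bounds on the dimension are not explicit, and we do not
decide the question for small spheres such as $S^5$ and $S^7$.

Our construction resembles the method of graphs in \cite{LL}, which goes
back to \cite{W}. There one deforms a submanifold of a product while
keeping the Jacobian $*\Omega$ of a projection positive, and in the
applications one rescales to make singular values small. Both devices
have analogues here. The flow itself is not used, since the deformations that we
need are explicit.

Near one fiber, the base of a fibration is a submanifold of
$\C^n\times\C^n$ on which a whole circle of Jacobians $*\Omega_z$ is
positive. It therefore defines a loop of diffeomorphisms of $\C^n$
which is affine in $z$. We first show that any compact family of loops
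of diffeomorphisms of $\R^k$ can be put in this form, once enough
variables are added. This is a nonlinear version of the linearization
of clutching functions by Atiyah and Bott \cite{AB}; a related
reduction of degree appears in \cite{BCW}. The added variables are
then used as parameters, through maps from spheres of high dimension
into one fixed sphere. This use of compositions in diffeomorphism
groups is borrowed from Burghelea and Lashof \cite{BL} and Crowley and
Schick \cite{CS}. The resulting fibrations are detected by exotic
spheres.

The construction and the topological background are in \S 2. Theorems
\ref{thm1} and \ref{thm2} are proved in \S 3 and \S 4, and \S 5
contains the corollaries.

\section{Preliminaries}
Let $S=S^{2n+1}\subset\C\times\C^n$, and let $\cH$ be its standard
Hopf fibration. The other Hopf fibrations are the images of $\cH$
under $O(2n+2)$.

A closed $2n$-dimensional submanifold $\Gamma$ of the Grassmannian is
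the base of a smooth great circle fibration exactly when the map
\[
\{(\Pi,x):\Pi\in\Gamma,\ x\in\Pi\cap S\}\to S,\qquad (\Pi,x)\mapsto x,
\]
is a diffeomorphism. Thus $\fF_n$ is open in the space of closed
submanifolds, and continuous families in $\fF_n$ can be approximated
by smooth ones. A smooth path $\cF_s$ of fibrations of $S$ by circles
is always induced by an isotopy of $S$. To see this, lift
$\partial/\partial s$ first to the union of the bases and then to
$S\times[0,1]$, and integrate.

Write $\cD_k$ for the group of compactly supported diffeomorphisms of
$\R^k$. Families and homotopies in $\cD_k$ are smooth and have a
common compact support. We will often use the following fact. A smooth
self-map of $\R^k$ with positive Jacobian which is the identity
outside a compact set is a covering map, and so belongs to $\cD_k$.

We parametrize the complement of $S\cap(\{0\}\times\C^n)$ in $S$ by
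\[
\iota(\zeta,w)=\frac{\zeta\,(1,w)}{\sqrt{1+|w|^2}},\qquad
(\zeta,w)\in S^1\times\C^n .
\]
The fibers of $\cH$ in this chart are the circles $S^1\times\{w\}$. A
loop $G_z\in\cD_{2n}$, $z\in S^1$, defines a diffeomorphism $\Phi[G]$
of $S$ by
\begin{equation}\label{Phi}
\Phi[G]\big(\iota(\zeta,w)\big)=\iota\big(\zeta,G_{\zeta^{-2}}(w)\big),
\end{equation}
extended by the identity. It commutes with the antipodal map. Freely
homotopic loops give isotopic diffeomorphisms, both of $S$ and of
$\RP^{2n+1}$.

For $z\in S^1$, let $\Omega_z$ be the parallel $2n$-form on
$\C^n\times\C^n$ obtained by pulling back the volume form under
$(w,w')\mapsto w+zw'$. A smooth map $(P,Q):\C^n\to\C^n\times\C^n$ is
called {\it admissible} if it equals $(\id,0)$ outside a compact set
and every $*\Omega_z$ is positive along it, that is,
\[
\det\nolimits_{\R}\,d(P+zQ)>0\quad\mbox{for all } z\in S^1 .
\]
For example, the graph $(\id,Q)$ of a compactly supported map $Q$ with
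Lipschitz constant less than $1$ is admissible.

\begin{pro}\label{graph}
If $(P,Q)$ is admissible, then $\Phi[P+zQ]$ carries $\cH$ to a smooth
great circle fibration.
\end{pro}
\begin{proof}
Each $P+zQ$ lies in $\cD_{2n}$, so the image of $\cH$ is a smooth
fibration. By (\ref{Phi}), the image of $\iota(\zeta,w)$ is a positive
multiple of
\[
\big(\zeta,\ \zeta P(w)+\bar\zeta Q(w)\big).
\]
This expression is real linear and injective in $\zeta\in\C$. Hence
$S^1\times\{w\}$ is mapped onto a great circle. The fibers outside the
chart do not move.
\end{proof}

The next proposition is the main step. It is essential that $n_0$ does
not depend on the maps $\gamma_\tau$.

\begin{pro}\label{lin}
Let $\psi_{z,\sigma}\in\cD_k$, $(z,\sigma)\in S^1\times S^a$, be a
family which is the identity when $z$ is near $1$ or $\sigma$ is near
the base point. There is an $n_0$ with the following property.

Let $n\geq n_0$ and $l=2n-k$. Let $\gamma_\tau:\R^l\to S^a$ be a
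smooth family of maps, with $\tau$ in a compact manifold, which equal
the base point outside a common compact set. Then for all small
$\delta>0$ there are admissible maps $(P_\tau,Q_\tau)$, smooth in
$\tau$ and $\delta$, such that:
\begin{itemize}
\item[(i)] The family $P_\tau+zQ_\tau$ is homotopic in $\cD_{2n}$ to
\[
\widehat\psi_{z,\tau}(u,v)=\big(u,\psi_{z,\gamma_\tau(u)}(v)\big),
\qquad (u,v)\in\R^l\times\R^k .
\]
\item[(ii)] $(P_\tau,Q_\tau)$ depends only on the map $\gamma_\tau$
and on $\delta$. If $\gamma_\tau$ is constant, it is the graph of a
fixed map $Q_*$ with Lipschitz constant less than $1$.
\end{itemize}
\end{pro}
\begin{proof}
Truncate the Fourier series of $\psi_{z,\sigma}(v)-v$ in $z$, and put
\[
\psi^d_{z,\sigma}(v)=v+c_0(\sigma,v)
 +\mathrm{Re}\sum_{j=1}^d z^jc_j(\sigma,v),
\]
where $c_0$ takes values in $\R^k$ and $c_1,\ldots,c_d$ in $\C^k$. The
coefficients are smooth, and vanish when $|v|$ is large or $\sigma$ is
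near the base point. The truncations converge uniformly together with
their $v$-derivatives. So we can fix $d\geq1$ such that
\begin{equation}\label{trunc}
(1-s)\psi^d_{z,\sigma}+s\psi_{z,\sigma}\in\cD_k
\quad\mbox{for all $z$, $\sigma$ and } 0\leq s\leq 1 .
\end{equation}
Set $n_0=kd$.

For $n\geq n_0$ write $\C^n=(\C^k)^d\times\C^{n-kd}$, and let $K$ be
the nilpotent complex linear map
\[
K(w_1,\ldots,w_d,w_{d+1})=(w_2,\ldots,w_d,0,0).
\]
Put $v=\mathrm{Re}\,w_1\in\R^k$, and let $u\in\R^l$ denote the other
real coordinates of $w$. Choose a compactly supported smooth function
$\chi$ which is $1$ on the unit ball. Fix $\varepsilon>0$ so small
that
\[
Q_*(w)=-\varepsilon\chi(w)Kw
\]
has Lipschitz constant less than $1$. Then $B_z=\id+zQ_*$ lies in
$\cD_{2n}$, and $B_z=I-\varepsilon zK$ on the unit ball.

We omit $\tau$ from the notation and regard
$c_j=c_j(\gamma_\tau(u),v)$ as compactly supported functions on
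$\C^n$. Define
\begin{align*}
f&=(c_0,0,\ldots,0),\qquad
h=(c_1,\varepsilon^{-1}c_2,\ldots,\varepsilon^{1-d}c_d,0),\\
H_z&=(I-\varepsilon zK)^{-1}(f+zh)
 =f+\sum_{j=1}^{d}\varepsilon^{j-1}z^{j}K^{j-1}h ,
\end{align*}
where we used $Kf=0$ and $K^d=0$. Let $H_z'$ and $H_z''$ be the $u$
and $v$ components of $H_z$. The first block of
$\varepsilon^{j-1}K^{j-1}h$ is $c_j$, so
\begin{equation}\label{key}
v+H_z''(u,v)=\psi^d_{z,\gamma_\tau(u)}(v).
\end{equation}

We have no control on $H_z'$, but rescaling removes it from the
Jacobian. For a map $F$ on $\C^n$ put
$F^\delta(u,v)=\delta^2F(u/\delta,v/\delta^2)$, and define
\[
P=\id+f^\delta,\qquad Q=Q_*+h^\delta .
\]
Property (ii) is clear. When $\delta$ is small, both $w$ and
$w+H_z^\delta(w)$ lie in the unit ball for every $w$ in the support of
$f^\delta$ or $h^\delta$. As $B_z$ is linear there,
\begin{equation}\label{factor}
P+zQ=B_z\circ(\id+H_z^\delta)
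\end{equation}
on these supports. Outside them both sides equal $B_z$.

For $0\leq s\leq 1$, the differential of
$\id+(sH_z',H_z'')^\delta$ is
\[
\left(\begin{array}{cc}
I+s\delta\,\partial_uH_z' & s\,\partial_vH_z'\\
\delta\,\partial_uH_z''   & I+\partial_vH_z''
\end{array}\right),
\]
evaluated at $(u/\delta,v/\delta^2)$. By (\ref{key}) its determinant
is $\det\partial_v\psi^d+O(\delta)$, uniformly in all variables. By
(\ref{trunc}) and compactness, $\det\partial_v\psi^d$ has a positive
lower bound. Hence all these maps lie in $\cD_{2n}$ for small
$\delta$. Taking $s=1$ and using (\ref{factor}), we see that $(P,Q)$
is admissible.

The homotopy in (i) has four stages. First contract $Q_*$ to zero in
the factor $B_z$ of (\ref{factor}). Next let $s$ go from $1$ to $0$.
The result is the conjugate of
$(u,v)\mapsto(u,\psi^d_{z,\gamma_\tau(u)}(v))$ by the linear map
$(u,v)\mapsto(\delta u,\delta^2v)$. Then deform this linear map to the
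identity. Finally use (\ref{trunc}).
\end{proof}

We next recall some differential topology. Let $\Theta_r$, $r\geq7$,
be the group of homotopy $r$-spheres, and let $\pi_r^s=\pi_r(SG)$ be
the stable stem. We say that $\Sigma\in\Theta_r$ {\it represents}
$x\in\pi_r^s$ if $\Sigma$ has a framing with bordism class $\pm x$.

\begin{itemize}
\item[(T1)] The twisted sphere construction $f\mapsto\Sigma_f$
identifies both $\pi_0\cD_{r-1}$ and
$\pi_0\mathrm{Diff}^+(S^{r-1})$ with $\Theta_r$ (Smale and Cerf; see
\cite{CS}). Suppose an oriented $r$-manifold is cut along a two-sided
hypersurface and reglued by a diffeomorphism $f$ supported in a
coordinate cell. The result is its connected sum with $\pm\Sigma_f$.

\item[(T2)] We have $\Theta_r=\pi_r(PL/O)$. The image of $\Sigma$ in
$\pi_r(G/O)$ is its normal invariant, and $\Sigma$ represents $x$
exactly when this is the image of $\pm x$. Every class of odd order in
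$\pi_r^s$ is represented by a homotopy sphere. See \cite{KM,MM}.

\item[(T3)] Let $k\geq6$. Morlet's equivalence
$\cD_k\simeq\Omega^{k+1}(PL_k/O_k)$ gives
$\pi_r\cD_k=\pi_{r+k+1}(PL_k/O_k)$. The Gromoll map
$\lambda:\pi_r\cD_k\to\Theta_{r+k+1}$ sends a compactly supported
family $f_u$, $u\in\R^r$, to the twisted sphere of
$(u,v)\mapsto(u,f_u(v))$. Up to sign, it is induced by
$PL_k/O_k\to PL/O$. See \cite{BL} and \cite[\S 2]{CS}.
\end{itemize}

Composition in the homotopy groups of $SG$ is the stable product. So
(T2) and (T3) give the following rule.

\begin{itemize}
\item[(T4)] Let $\xi\in\pi_r(PL_k/O_k)$ with $r\geq k+1$, and suppose
that $\lambda(\xi)$ represents $x$. If $\gamma:S^{r'}\to S^r$ has
stable class $y$, then $\lambda(\xi\circ\gamma)$ represents $xy$. By
adjunction, the same holds for compositions in $\pi_*\cD_k$.
\end{itemize}

\begin{rem}\label{desusp}
Write $E$ for suspension. Let $V$ be a finite complex, and consider
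stable maps $f:S^r\to V$, $A:E^eV\to V$ and $g:V\to S^{r'}$. After a
fixed number of suspensions all three are maps of spaces. Hence there
is one $a_0$ such that every class $gA^jf$, $j\geq0$, comes from a map
into $S^a$ whenever $a\geq a_0$.
\end{rem}

\section{Proof of Theorem 1}
We begin with the obstruction. It is a statement about the inertia
group of $\CP^m$; see \cite{BK} for the study of such groups by stable
cohomotopy.

\begin{pro}\label{obs}
Let $m=n+1\geq5$ and $m\equiv2\pmod 3$. Let $\Phi$ be an orientation
preserving diffeomorphism of $S$ such that $\Sigma_\Phi$ represents
$x\in\pi^s_{2m}$. Suppose that a diffeomorphism isotopic to the
identity carries $\Phi(\cH)$ to a Hopf fibration. Then the image of
$x$ in the string bordism group $\Omega^{String}_{2m}$ is annihilated
by a power of $2$.
\end{pro}
\begin{proof}
By assumption $\Phi$ is isotopic to $R\circ\Psi$, where $R$ is
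orthogonal and $\Psi$ permutes the fibers of $\cH$. After changing $R$
by complex conjugation if necessary, $\Psi$ preserves their
orientations. For $X\in S$ write
\[
\Psi(e^{i\theta}X)=e^{i(\theta+\rho_X(\theta))}\Psi(X),
\]
where $\rho_X$ is periodic, $\rho_X(0)=0$ and $1+\rho_X'>0$. Let
$\bar\rho(X)$ be the mean of $\rho_X$. Then
$\bar\rho(e^{i\theta}X)=\bar\rho(X)-\rho_X(\theta)$. It follows that
$e^{is\bar\rho}\Psi$, $0\leq s\leq1$, is an isotopy from $\Psi$ to an
$S^1$-equivariant diffeomorphism. So we may assume that $\Psi$ is
equivariant.

Now $\CP^m$ is the union along $S$ of the ball $D^{2m}$ and the disk
bundle $W=S\times_{S^1}D^2$. The map $R$ extends over the ball and
$\Psi$ extends over $W$. Hence gluing $\partial W$ to
$\partial D^{2m}$ by $\Phi$ gives $\CP^m$ again. By (T1),
$\CP^m\#\Sigma$ is diffeomorphic to $\CP^m$, where
$\Sigma=\pm\Sigma_\Phi$.

Every homotopy self-equivalence of $\CP^m$ is homotopic to the
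identity or to complex conjugation. Therefore the natural homotopy
equivalence $\CP^m\#\Sigma\to\CP^m$ is homotopic to a diffeomorphism,
and its normal invariant vanishes. This invariant is the pull-back of
that of $\Sigma$ by the collapse map $\kappa:\CP^m\to S^{2m}$. By (T2)
and the exact sequence
\[
[\CP^m,SO]\to[\CP^m,SG]\to[\CP^m,G/O],
\]
the class $\kappa^*x$ comes from $[\CP^m,SO]$. This is a finite
$2$-group, because $\CP^m$ has only even cells and each even homotopy
group of $SO$ is $0$ or $\Z/2$. Both the first arrow and
$\kappa^*:\pi_{2m}(SG)\to[\CP^m,SG]$ are homomorphisms. Hence
$(2^ex)\circ\kappa$ is stably null-homotopic for some $e$.

Write $m=3r-1$, and let $Y\subset\CP^{m+r}$ be a smooth complete
intersection of $r$ quadrics. Its stable tangent bundle is
$4r\,\mathcal O(1)-r\,\mathcal O(2)$, so $c_1(Y)$ is even and
$p_1(Y)=0$. By the Lefschetz theorem $H^4(Y;\Z)$ is torsion free. Thus
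$Y$ is a string manifold. A generic linear projection
$\pi:Y\to\CP^m$ has degree $2^r$. Pairing the stable cohomotopy class
$(2^ex)\circ\kappa\circ\pi=0$ with the fundamental class of $Y$ in
string bordism, we obtain
\[
0=\big\langle 2^ex,(\kappa\circ\pi)_*[Y]\big\rangle=2^{e+r}x
\quad\mbox{in }\Omega^{String}_{2m}.
\]
\end{proof}

In (\ref{Phi}) the loop is traversed twice, so we look for classes of
odd order. We quote three results, in which $\tmf$ is the spectrum of
topological modular forms localized at $3$.

\begin{itemize}
\item[(S1)] There is a ring homomorphism
$\Omega_*^{String}\to\pi_*\tmf$ compatible with the unit maps from
$\pi_*^s$. The elements $\beta\in\pi_{10}\tmf$ and
$\Delta^3\in\pi_{72}\tmf$ satisfy $\beta^4\Delta^{3j}\neq0$ for all
$j\geq0$. See \cite[Chapters 10 and 13]{DFHH}.

\item[(S2)] The Smith--Toda complex $V(1)$ at the prime $3$ has a
stable self-map $v_2^9:E^{144}V(1)\to V(1)$ \cite{BP}. Composing its
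$j$-th iterate with $v_2:S^{16}\to V(1)$ and the projection
$V(1)\to S^6$ gives the $3$-primary class
\[
y_j=\beta_{9j+1}\in\pi^s_{144j+10}.
\]

\item[(S3)] The image of $y_j$ in $\pi_*\tmf$ is
$\pm\beta\Delta^{6j}$ \cite{BS}.
\end{itemize}

\begin{thm}\label{thm1}
For every sufficiently large $j$, the sphere $S^{144j+39}$ has a
smooth great circle fibration which is not carried to a Hopf fibration
by any diffeomorphism isotopic to the identity. Hence it cannot be
deformed to a Hopf fibration, even through smooth fibrations by
arbitrary circles.
\end{thm}
\begin{proof}
We first choose the family $\psi$, independently of $j$. By (S2) and
Remark \ref{desusp}, there is an $a_0$ such that every $y_j$ comes
from a map into $S^a$ whenever $a\geq a_0$. Fix $t$ with
$q=144t+10\geq a_0$, and put
\[
k=q-1,\qquad a=2q-1 .
\]
By (T1)--(T3) there is $\xi_0\in\pi_0\cD_k=\pi_q(PL_k/O_k)$ such that
$\lambda(\xi_0)$ represents $y_t$. Compose $\xi_0$ with maps
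$S^{3q}\to S^{2q}\to S^q$, each of stable class $y_t$. We obtain
\[
\xi\in\pi_{3q}(PL_k/O_k)=\pi_{a+1}\cD_k ,
\]
and $\lambda(\xi)$ represents $y_t^3$ by (T4). Since
$S^{a+1}=S^1\wedge S^a$, the class $\xi$ is given by a family
$\psi_{z,\sigma}$ as in Proposition \ref{lin}. Let $n_0$ be the
corresponding constant.

Now let $j\geq3t$ be so large that $n=72j+19\geq n_0$. Then
$2n+1=144j+39$ and
\[
l=2n-k=a+144(j-3t)+10 .
\]
So there is a smooth map $\gamma:\R^l\cup\{\infty\}\to S^a$ of stable
class $y_{j-3t}$ which equals the base point near infinity. Apply
Proposition \ref{lin} to this single map, and put $\Phi=\Phi[P+zQ]$.
By Proposition \ref{graph}, $\cF=\Phi(\cH)$ is a smooth great circle
fibration.

By Proposition \ref{lin}(i), $\Phi$ is isotopic to
$\Phi[\widehat\psi]$. The latter is the identity near $\zeta=\pm1$.
So it is the product of two diffeomorphisms, with compact supports in
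the cells $\{\pm\mathrm{Im}\,\zeta>0\}\times\C^n$. They are conjugate
by the antipodal map, which is isotopic to the identity. In the
coordinates $(z,u,v)$ with $z=\zeta^{-2}\in S^1\setminus\{1\}$, each
of them is
\[
(z,u,v)\mapsto\big(z,u,\psi_{z,\gamma(u)}(v)\big).
\]
The family $\psi_{z,\gamma(u)}$ has class
$\xi\circ E\gamma\in\pi_{l+1}\cD_k$. Hence
$\Sigma_\Phi=\pm2\lambda(\xi\circ E\gamma)$, and by (T4) this sphere
represents
\[
x=2\,y_t^3\,y_{j-3t}.
\]

By (S1) and (S3), the image of $x$ in the $3$-local group
$\pi_*\tmf$ is $\pm2\beta^4\Delta^{6j}\neq0$. Thus no power of $2$
annihilates $x$ in string bordism. Since $n+1=72j+20\equiv2\pmod3$,
Proposition \ref{obs} gives the first assertion. The second follows
because a deformation of fibrations is induced by an isotopy.
\end{proof}

\section{The case of families}
In this section we work on $\RP^{2n+1}$, where the loop in (\ref{Phi})
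is traversed only once. Classes of order $2$ are then visible. As in
Hitchin's work \cite{H}, we detect them by the ring homomorphism
$\alpha:\Omega^{Spin}_*\to KO_*$. Recall that the product of the
nonzero elements of $KO_{8s+1}$ and $KO_{8j+1}$ is nonzero. We need
two further results.

\begin{itemize}
\item[(S4)] There are classes $\mu_{8j+1}\in\pi^s_{8j+1}$, $j\geq0$,
with $\alpha(\mu_{8j+1})\neq0$. They have the form in Remark
\ref{desusp}, where $A$ is the Adams self-map of the mod $2$ Moore
complex \cite{A}.

\item[(S5)] For each $s\geq1$ there is $\xi\in\pi_{8s-6}\cD_6$ such
that $\alpha(\lambda(\xi))\neq0$ in $KO_{8s+1}$ \cite{CSS}.
\end{itemize}

\begin{thm}\label{thm2}
Let $n$ be odd and sufficiently large, and choose $p\in\{2,6\}$ so
that $8$ divides $2n+p$. Then $\pi_p(\fF_n)$, based at a Hopf
fibration, has a nonzero element of finite order. Hence $\fF_n$ does
not deformation retract to the Hopf fibrations.
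\end{thm}
\begin{proof}
Fix $s$ so large that every $\mu_{8j+1}$ comes from a map into $S^a$,
where $a=8s-7$. Take $k=6$, and let $\psi$ be a family whose class is
the element $\xi$ of (S5). Let $n\geq n_0$ and $l=2n-6$.

An element of $\pi_{p+l}(S^a)$ is given by a family
$\gamma_\tau:\R^l\to S^a$, $\tau\in S^p$, which is the constant map
for $\tau$ near the base point. Propositions \ref{graph} and \ref{lin}
turn it into a family
\[
\cF_\tau=\Phi_\tau(\cH)\in\fF_n,\qquad
\Phi_\tau=\Phi[P_\tau+zQ_\tau].
\]
This family is based at the fibration given by the graph of $Q_*$,
which is joined to $\cH$ by contracting $Q_*$ to zero. The
construction applies to homotopies as well, and $\delta$ can always be
decreased. By Proposition \ref{lin}(ii) it respects juxtaposition in
$\tau$. We therefore have a homomorphism
\[
\pi_{p+l}(S^a)\to\pi_p(\fF_n).
\]
For large $n$ its source is finite, and $p+l=a+8j+1$ with $j\geq0$.
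Choose $\gamma$ of stable class $\mu_{8j+1}$. We claim that its image
is nonzero.

Glue two copies of $D^{p+1}\times\RP^{2n+1}$ along their boundaries by
the family induced by $\Phi_\tau$, and call the result $T$. By
Proposition \ref{lin}(i), the gluing map is isotopic to
\[
(\tau,z,u,v)\mapsto\big(\tau,z,u,\psi_{z,\gamma_\tau(u)}(v)\big),
\]
which is supported in one cell of $S^p\times\RP^{2n+1}$. By (T1),
\[
T\cong(S^{p+1}\times\RP^{2n+1})\,\#\,\Sigma,\qquad
\Sigma=\pm\lambda(\xi\circ E\gamma).
\]
By (T4) we have
$\alpha(\Sigma)=\alpha(\lambda(\xi))\,\alpha(\mu_{8j+1})\neq0$. Every
spin structure on $S^{p+1}\times\RP^{2n+1}$ extends over
$D^{p+2}\times\RP^{2n+1}$. It follows that $T$ is not the boundary of
a compact spin manifold.

Suppose that $\cF_\tau$ extends to a family over $D^{p+1}$. We may
take the extension smooth and radially constant near the boundary. Use
$\cH$ on the first half of $T$ and this extension on the second. Then
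$T$ becomes an oriented circle bundle over a manifold $B$, and $B$ is
a $\CP^n$-bundle over $S^{p+1}$. Since $p\geq2$, the manifold $B$ is
simply connected and $H^2(B;\Z/2)$ injects into $H^2(\CP^n;\Z/2)$.
Now $w_2(\CP^n)=0$ because $n$ is odd, and the Euler class of
$\RP^{2n+1}\to\CP^n$ is even. Hence the disk bundle associated with
$T\to B$ is spin. Its boundary is $T$, and this contradiction proves
the claim.

Finally, the Hopf fibrations form the space $O(2n+2)/U(n+1)$. By Bott
periodicity, its groups $\pi_2$ and $\pi_6$ are both $\Z$ for large
$n$. As these have no torsion, it is not a deformation retract of
$\fF_n$.
\end{proof}

\section{Application}
The first corollary shows that the convergence theorems of
\cite{TW,LL}, which cover all great circle fibrations of $S^3$, have
no counterpart for the whole of $\fF_n$.

\begin{cor}\label{cor1}
In the dimensions of Theorem \ref{thm1}, there is a base in $\fF_n$
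whose mean curvature flow in the Grassmannian cannot both stay in
$\fF_n$ for all time and converge smoothly to the base of a Hopf
fibration.
\end{cor}
\begin{proof}
Start from the base of the fibration in Theorem \ref{thm1}. A flow
with both properties, together with its limit, would be a path in
$\fF_n$ ending at a Hopf fibration.
\end{proof}

On the other hand, the obstruction is invisible in the $C^0$ topology.

\begin{cor}\label{cor2}
The fibration in Theorem \ref{thm1} can be chosen arbitrarily
$C^0$-close to a Hopf fibration, and equal to it outside an
arbitrarily small neighborhood of one fiber.
\end{cor}
\begin{proof}
Let $(P,Q)$ be the admissible map in the proof of Theorem \ref{thm1}.
The maps $w\mapsto(sP(w/s),sQ(w/s))$, $0<s\leq1$, are admissible and
give a smooth path in $\fF_n$. So each of the resulting fibrations
satisfies the conclusion of that theorem. As $s\to0$ these maps
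converge uniformly to $(\id,0)$, and they agree with it outside a ball
of radius $O(s)$.
\end{proof}

\end{document}
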